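\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\Qbar{\overline{\QQ}}
\def\Mbar{\overline{M}}
\def\calA{\mathcal{A}}
\def\calC{\mathcal{C}}
\def\calF{\mathcal{F}}
\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calR{\mathcal{R}}
\def\calS{\mathcal{S}}
\def\sM{\mathsf{M}}
\def\sN{\mathsf{N}}
\def\fM{\mathfrak{M}}
\def\fN{\mathfrak{N}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\rig{\mathrm{rig}}
\def\red{\mathrm{red}}
\def\Gcon{\Gamma_{\mathrm{con}}}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
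\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Local companions and \'etale semistable reduction of overconvergent $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that an overconvergent $F$-isocrystal on a smooth variety over any
algebraically closed field of characteristic $p$ has a local companion: a lisse
$\ell$-adic sheaf of the same rank on which inertia has the same traces along
every formal arc. We deduce that over any perfect field, an overconvergent
$F$-isocrystal on any smooth variety becomes semistable on a finite \'etale
cover. The proof deforms the isocrystal to one with a Frobenius structure over a
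finite field, using a fixed point theorem for polarized self-maps of rigid spaces.
\end{abstract}

\section{Introduction}

Overconvergent $F$-isocrystals play the part in rigid cohomology that lisse
$\ell$-adic sheaves play in \'etale cohomology, and much of their theory rests on
the control of ramification. Kedlaya \cite{K01} showed that over $k((t))$
unipotency is equivalent to semistability, which turned Crew's monodromy
conjecture into a question of semistable reduction. The conjecture was proved by
Andr\'e \cite{And}, Mebkhout \cite{Meb} and Kedlaya \cite{K04}. Its global form,
conjectured by Shiho and proved by Kedlaya \cite{K11}, says that an overconvergent
$F$-isocrystal on a smooth variety $X$ becomes semistable on an alteration of $X$.

For an $\ell$-adic sheaf more is true: a finite \'etale cover of $X$ suffices,
because one can trivialize the sheaf modulo $\ell^2$. An isocrystal has no
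residual representation to trivialize, a discrepancy pointed out in the
introduction to \cite{K22}. Finite \'etale covers are known to suffice for curves,
for unit-root objects by Tsuzuki \cite{Tsu}, and over finite fields by Abe and
Esnault \cite{AE}. The last result uses $\ell$-adic companions, which are defined
by traces of Frobenius and come from the Langlands correspondence. Over a general
field there are no such traces, and an $F$-isocrystal need not descend to a
finitely generated subfield. It is not even evident that a variety carrying a
wildly ramified $F$-isocrystal has any nontrivial \'etale cover.

In this paper we show that companions exist over every algebraically closed
field, once traces of Frobenius are replaced by traces of inertia. For each
overconvergent $F$-isocrystal on a smooth variety $X$ and each $\ell \neq p$, we
construct a lisse $\Qbar_\ell$-sheaf on $X$ of the same rank which has the same
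inertia character along every formal arc (Theorem~\ref{main}). Semistable
reduction on a finite \'etale cover follows, for all smooth varieties over all
perfect fields (Corollary~\ref{maincor}).

We use the theorem of \cite{K11} to regard the isocrystal as an equivariant
logarithmic isocrystal on a Galois alteration. Its inertia characters are then
characters of finite groups, so they survive deformation. We construct a moduli
space for such objects, although the alteration need not lift to characteristic
zero, and specialize to a finite field. This loses the Frobenius structure. The
central step recovers one, by finding a periodic point of Frobenius pullback with
the prescribed characters (Theorems~\ref{fixed} and~\ref{periodic}). That point
has a companion in the usual sense, which we lift back to $X$.

Several ideas here have precedents. Deforming to an arithmetic object and taking
its companion is the method of Drinfeld \cite{Dri} and of de~Jong and Esnault
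\cite{dJE}. Periodic points of Frobenius pullback on moduli of bundles were used by
Esnault and Mehta \cite{EM}. Deligne \cite{D15} proposed to study Frobenius pullback
as an analytic self-map of a moduli space of connections. Abe and Yu \cite{AY}
have recently constructed this map for tame isocrystals on liftable varieties, and
expressed the number of its fixed points by a trace formula. We use the map only
for curves, but we need to know that it is polarized, and that every nonempty
closed invariant subspace contains a periodic point. The corresponding statement for
projective varieties is due to Fakhruddin \cite{Fak}. Our proof is different, and
uses the commutator identity behind coherent fixed point formulas such as that of \cite{Ful}.

Throughout, $k$ is an algebraically closed field of characteristic $p$, $W$ is its
Witt ring, and $\ZZ_q = W(\FF_q)$. Isocrystals over $k$ have coefficients in
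$W[1/p]$, and Frobenius structures may involve any power of Frobenius. We fix
$\ell \neq p$ and embed $\Qbar$ in $\Qbar_\ell$ and in
$\Qbar_p \subset \overline{W[1/p]}$.

\section{Logarithmic crystals and their properties}

\subsection{Crystals} \label{sec:crystals}

Let $\Lambda$ be $W$, $\ZZ_q$, or the $p$-adic completion of a smooth
$\ZZ_q$-algebra, and put $S = \Spec \Lambda/p$. Let $Y$ be smooth and projective
over $S$, with geometrically connected fibres of dimension $d \geq 1$, and let
$D = \sum D_i$ be a relative strict normal crossings divisor. Let a finite group
$G$ act on $(Y,D)$, so that each $gD_i$ is equal to $D_i$ or disjoint from it. Fix
a $G$-linearized ample bundle $\calO(1)$. We write $\Omega^j$ for forms with
logarithmic poles, and $t_i$ for a local equation of $D_i$.

Let $R$ be a $\Lambda$-algebra in which $p$ is nilpotent. A \emph{crystal over $R$}
is a crystal on the log crystalline site of $(Y,D)/\Lambda$, with an action of $R$,
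whose value on each local smooth lift $U$ is finitely presented over
$\calO_U \otimes_\Lambda R$ and flat over $R$. By \cite[Theorem~6.2]{Kato}, it is a
collection of such modules with integrable log connections, having nilpotent
$p$-curvature modulo $p$, glued by Taylor isomorphisms. If $pR=0$, it is just such
a connection on $Y_R$. Crystals over adic rings are compatible systems. A crystal
$M$ of rank $n$ has \emph{nilpotent residues} if the $n$-th power of the residue
vanishes on each $M/t_iM$.

Let $\calO$ be a complete discrete valuation ring over $\Lambda$, with uniformizer
$\pi$ and residue characteristic $p$. A \emph{lattice} is a crystal $M$ over
$\calO$ with nilpotent residues such that $\Mbar = M/\pi M$ is torsion-free. If
$\Mbar$ is torsion-free, then so is $M$, and $M/t_iM$ is flat over $\calO$. The
condition on residues can then be checked after inverting $\pi$.

\begin{lemma} \label{free}
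If $\calO$ has characteristic zero and $M$ is a lattice, then $M[1/p]$ is locally free.
\end{lemma}
\begin{proof}
Complete at a closed point of the generic fibre of a local lift. We get a
torsion-free module $N$ over $L[[t_1,\dots,t_d]]$, where $L$ is a field of
characteristic zero. The commuting operators $t_i\partial_i$ are nilpotent on
$N/\fm N$, so their joint eigenvalues on $\fm^jN/\fm^{j+1}N$ are multi-indices of
degree $j$. Hence $N$ is the product of its generalized eigenspaces $N_\alpha$, and
$N_0 \cong N/\fm N$. The map $N_0[[t]] \to N$ is surjective by Nakayama's lemma. It
is the product of the injective maps $t^\alpha: N_0 \to N_\alpha$, so it is bijective.
\end{proof}

By an \emph{isocrystal} on $(Y,D)$ we mean a lattice in characteristic zero, up to
isogeny. A crystal which is locally free with nilpotent residues after inverting
$p$ defines an isocrystal, since its reflexive hull is a lattice. The proof of the
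lemma shows that horizontal maps have constant rank. So isocrystals form a
Tannakian category, and pullback is exact. An equivariant isocrystal has an
equivariant lattice, the reflexive hull of a sum of translates.

Let $F$ be the $q$-power Frobenius of $Y$. Pullback by $F$ is linear in the
coefficients when $\Lambda = \ZZ_q$, and semilinear when $\Lambda = \calO = W$. An
isocrystal $E$ is \emph{periodic} if $F^{m*}E \cong E$ for some $m\geq 1$, and a
choice of isomorphism makes it an \emph{$F$-isocrystal}. These are the same as
convergent log $F$-isocrystals with nilpotent residues, and they restrict to
overconvergent $F$-isocrystals on $Y-D$; see \cite[\S 5.3]{Shi} and \cite[\S 6]{K07}.

To compute extensions, embed $(Y,D)$ in a log smooth $\Lambda$-scheme $P$, for
instance a sum of line bundles over a product of projective spaces. A product of
copies of $P$ gives an equivariant embedding. Let $\calA$ be the sheaf of rings
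generated by the structure sheaf of the log divided power envelope and the log
vector fields of $P$. It is flat over $\Lambda$, and crystals over $R$ form a full
subcategory of the $\calA \otimes R$-modules \cite[Theorem~6.2]{Kato}. We take
$\Ext$ groups in the latter category. If $pR = 0$, the Koszul resolution and the
divided power Poincar\'e lemma give $\RHom(M,M')$ a finite filtration with quotients
\begin{equation} \label{ext}
\RHom_{\calO_{Y_R}}(M, M' \otimes \Omega^j)[-j], \qquad 0 \leq j \leq d.
\end{equation}
Here $M'$ need not be flat. For equivariant objects one applies $R\Gamma(G,-)$.

\subsection{Local characters}

Let $X$ be a smooth variety over $k$. An \emph{arc} of $X$ is a $k$-morphism
$\gamma: \Spec k'((t)) \to X$, with $k' \supseteq k$ algebraically closed. It is
\emph{algebraic} if it is defined over the fraction field of the henselization of
$k'[t]$ at $0$; it then comes from a point on the completion of a curve mapping to
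$X$. Let $I$ be the absolute Galois group of $k'((t))$.

For a lisse $\Qbar_\ell$-sheaf $V$ on $X$, let $\chi_{V,\gamma}$ be the character
of $I$ on $\gamma^*V$. For an overconvergent $F$-isocrystal $E$ of rank $n$, the
pullback $\gamma^*E$ is an $(F,\nabla)$-crystal over the ring $\Gcon$ of
\cite{K01}. By the local monodromy theorem, it becomes unipotent over the Robba
ring $\calR'$ of a finite Galois extension $k'((u))$. Then $I$ acts on the
$n$-dimensional space $(\gamma^*E \otimes \calR'[\log t])^{\nabla}$ through a
finite quotient. Its character $\chi_{E,\gamma}$ takes values in $\Qbar$. It is
constant exactly when $\gamma^*E$ is unipotent, that is, semistable
\cite[Theorem~4.1]{K01}.

\begin{lemma} \label{approx}
If $\gamma'$ is $t$-adically close enough to $\gamma$, then
$\chi_{E,\gamma'} = \chi_{E,\gamma}$.
\end{lemma}
\begin{proof}
We may assume that $X$ is affine with \'etale coordinates $x_i$. Lift $\gamma$ to a
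map $f$ from a weakly complete lift of $\calO(X)$ to $\Gcon$. Then $\gamma'$ has a
lift $f'$ with $f'(x_i) = f(x_i) + t^Na_i$, where $a_i \in W(k')[[t]]$ and $N$ is large.

Embed the module underlying $E$ as a summand of a free module, and let $v$ be an
element of it. The vectors $v_\mu = f^*(\partial^\mu v/\mu!)$ are analytic and
bounded on a fixed annulus $\rho \leq |t| < 1$. For some $c$ we have
$|v_\mu|_\rho = O(c^{|\mu|})$, since the $\partial_i$ are bounded operators on an
affinoid strict neighbourhood. Convergence gives
$|v_\mu|_1 = O((1+\epsilon)^{|\mu|})$ for all $\epsilon>0$. By the three circles
inequality, $|v_\mu|_{\rho^\theta} = O(c^{\theta|\mu|}(1+\epsilon)^{|\mu|})$ for
$0<\theta\leq 1$. So the Taylor series $\sum_\mu (t^Na)^\mu v_\mu$ converges on the
whole annulus once $c\rho^N<1$. Applied to generators of the ring, of $E$ and of
its dual, this gives a horizontal isomorphism $f'^*E \cong f^*E$ over the Robba ring.
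\end{proof}

Now let $(Y,D)$ be over $k$, and let $G$ act freely on a dense open
$Y^\circ \subseteq Y-D$. An arc $\gamma$ of $Y^\circ/G$ lifts to $Y^\circ$ over
some Galois extension $k'((u))$. The lift gives a homomorphism
$\tau \mapsto g_\tau$ from $I$ to $G$. It extends to $k'[[u]]$, and the image $y$ of
the closed point, its \emph{centre}, is fixed by each $g_\tau$.

Suppose $g \in G$ fixes a point $y$. It acts on the conormal line of each $D_i$
through $y$ by a root of unity $\epsilon_i$. Lift the log point $y$ to the Witt
ring using the chart $e_i \mapsto 0$, and let $g$ multiply $e_i$ by the
Teichm\"uller lift of $\epsilon_i$. Then $g$ acts on the value $M(y)$ of an
equivariant crystal on this thickening. The same construction works for a section
$y$ over $S$ which stays in one stratum of $D$. For an equivariant isocrystal $E$,
write $\tr_E(g,y)$ for the trace of $g$ on $E(y)$.

Next let $V$ be an equivariant lisse sheaf on $Y-D$, tame with unipotent monodromy
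along $D$. Let $U$ be the complement of $D$ in the strict localization at $y$. By
Abhyankar's lemma, $\pi_1(U)$ acts unipotently on $V$. So all lifts of $g$ to the
fundamental group of $[U/\langle g\rangle]$ have the same trace on $V$, which we
call $\tr_V(g,y)$. This definition makes sense over any regular base.

\begin{lemma} \label{traces}
Let $E$ be an equivariant $F$-isocrystal on $(Y,D)$, and let $V$ be as above.
\begin{enumerate}
\item[(a)] The functions $\tr_E(g,\cdot)$ and $\tr_V(g,\cdot)$ are constant on
connected components of $Y^g$. For $V$, this holds over any regular base.
\item[(b)] For an arc $\gamma$ of $Y^\circ/G$ with centre $y$, we have
$\chi_{E,\gamma}(\tau) = \tr_E(g_\tau,y)$ and $\chi_{V,\gamma}(\tau) = \tr_V(g_\tau,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $V$, part (b) holds by definition. Part (a) holds because a specialization in
$Y^g$ gives a $g$-equivariant map of strict localizations.

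For (a) for $E$, take a smooth connected curve $T \to Y^g$ with the pulled back log
structure. Locally it has a lift with a chart, on which $g$ acts only through the
Teichm\"uller lifts of the constants $\epsilon_i$. The value of $E$ there is a
vector bundle with a linear automorphism of finite order, so its trace is constant.

For (b), pull $E$ back to $W(k')[[u]]$. By Dwork's trick \cite[Lemma~4.3]{K01}, it
has a full set of horizontal sections which are polynomials in $\log u$ with
coefficients analytic on the open disc. Setting $u = \log u = 0$ identifies their
span with $E(y)$. Lift $\tau$ to an automorphism of $W(k')[[u]]$ sending $u$ to a
Teichm\"uller multiple of $u$ modulo $u^2$. Its action on horizontal sections is
then the action of $g_\tau$ on $E(y)$. This lift is congruent modulo $p$ to the
Galois action on the integral subring of $\calR'$. By the Taylor formula the two
act in the same way on horizontal sections, up to a change of the branch of
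$\log u$. Such a change is unipotent and does not affect traces.
\end{proof}

\subsection{Semistable lattices}

A torsion-free connection on $Y$ over a field is \emph{semistable} if no subsheaf
preserved by the connection has larger reduced Hilbert polynomial.
\emph{Slope semistability} is defined likewise. Beware that these are the notions
of Gieseker and Mumford, and have nothing to do with semistable reduction along an
arc. Slope semistable connections with given Hilbert polynomial have a bounded
family of underlying sheaves, by \cite[Lemma~3.3]{Sim} and \cite[Theorem~4.4]{L04}.

\begin{lemma} \label{langton}
Let $M$ be an equivariant lattice over $\calO$, in either characteristic. Then $M$
is isogenous to an equivariant lattice which either has semistable reduction, or
has a quotient lattice with smaller reduced Hilbert polynomial. The same holds for slopes.
\end{lemma}
\begin{proof}
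This is Langton's algorithm, as in \cite[proof of Theorem~2.B.1]{HL} and, for
connections, \cite[\S 5]{L14}. It treats the coefficients of the Hilbert polynomial
one at a time. Each step replaces $M$ by the kernel of $M \to \Mbar/B$, where $B$ is
the maximal destabilizing subconnection. Since $B$ is unique, it is preserved by
$G$. The new reduction is an extension of $B$ by $\Mbar/B$, so it is torsion-free.

Suppose the process does not stop. The cited proof shows that, after discarding
finitely many steps, the $j$-th lattice $M_j$ has $M/M_j$ flat over $\calO/\pi^j$
with reduction $\Mbar/B$. That argument uses only exact sequences and coherent
sheaves on the special fibre, so it applies to crystals. The limit of the $M/M_j$
is the required quotient.
\end{proof}

For an isocrystal $E$ with lattice $M$, define polynomials in $m$ by
\[
c_i(E) = \int_Y \ch_i(\Mbar)\, \ch(\calO(m))\, \td(Y).
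\]
They do not depend on the lattice, and their sum is the Hilbert polynomial of
$\Mbar$. We have $c_i(F^*E) = q^ic_i(E)$. Call $E$ \emph{admissible} if $c_i(E)=0$
for all $i \geq 1$. This condition is locally constant in flat families, is
preserved by $F^*$, and holds for periodic $E$.

\begin{prop} \label{lattice}
Suppose $\Lambda = \ZZ_q$ or $\Lambda = \calO = W$. Every isocrystal has slope zero.
Every admissible equivariant isocrystal has an equivariant lattice with semistable reduction.
\end{prop}
\begin{proof}
The slope can be computed on a general complete intersection curve, along which
$\Mbar$ is locally free. Lifting the curve, we obtain a log connection in
characteristic zero with nilpotent residues. Its degree is zero by the residue formula.

Let $E$ be admissible and let $E'$ be a subobject. For each $j$, apply
Lemma~\ref{langton} for slopes, ignoring $G$. It gives lattices in $F^{j*}E'$ and
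$F^{j*}(E/E')$ with slope semistable reductions. The direct sum of these reductions
is slope semistable, and its Hilbert polynomial does not depend on $j$. These sums
therefore form a bounded family, and so do their summands. Thus
$\sum_i q^{ij}c_i(E')$ takes finitely many values as $j$ varies, so $E'$ is
admissible. Hence all quotients of $E$ have the reduced Hilbert polynomial of
$\calO_Y$, and Lemma~\ref{langton} gives the result.
\end{proof}

Suppose now that $\Lambda = \ZZ_q$, and put
$H_Y = \bigoplus_{i=1}^n H^0(Y, \mathrm{Sym}^i F_{\mathrm{abs}}^*\Omega^1)$. A flat
family $M$ of torsion-free integrable connections of rank $n$ over an
$\FF_q$-algebra $R$ is locally free outside a set of fibrewise codimension two. So
the characteristic polynomial of its $p$-curvature is an element
$h(M) \in H_Y \otimes R$. For a lattice $M$ in an isocrystal $E$, apply this to
$M/pM$ and put
\[
r(E) = \max\{|p|^{1/2}, |h(M)|\},
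\]
where the norm is computed in an $\FF_q$-basis of $H_Y$.

\begin{lemma} \label{hitchin}
The class of $h(M)$ modulo $p^{1/2}$ can be computed from any lattice at the
generic point of $Y$ which is stable under the connection. In particular $r(E)$ is
well defined, and $r(F^*E) = |p|^{1/2}$.
\end{lemma}
\begin{proof}
Adjoin $a = p^{1/2}$ to $\calO$. Two lattices $M' \subseteq M$ are joined by the
chain $M'+a^jM$, so we may assume $aM \subseteq M' \subseteq M$. Let $B$ be the
matrix of the inclusion, and let $A, A'$ lift the matrices of the $p$-curvatures.
Then $AB \equiv BA' \pmod p$ and $aB^{-1}$ is integral. So
$B^{-1}AB \equiv A' \pmod a$. For the last assertion, $F^*M$ has zero $p$-curvature.
\end{proof}

\subsection{Restriction to hyperplane sections}

Abe and Esnault \cite[\S 2]{AE} prove the following in the presence of Frobenius
structures. We need it for isocrystals which are not even convergent, so we adapt
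instead the twisting argument of Berthelot \cite{Ber}.

\begin{prop} \label{lefschetz}
Let $\Lambda=\ZZ_q$ and $d \geq 2$. Let $Y'$ be a smooth hyperplane section for
some projective embedding, transversal to the strata of $D$. Then restriction of
isocrystals to $(Y', D \cap Y')$ is fully faithful.
\end{prop}
\begin{proof}
It is faithful, being an exact tensor functor. We must show that horizontal
sections of $E|_{Y'}$ extend to $Y$. Choose the ambient space $P$ so that $Y'$ is
cut out by a linear coordinate $t$ on one of its projective factors. Take a lattice
in $E$ of the form $M = N^\vee$, with $N$ a lattice.

Let $K_0$ be the de Rham complex of $M$ on the divided power envelope. For
$a \geq 1$, let $K_a$ be the de Rham complex of $t^aM$ with an additional
logarithmic pole along $t=0$. Then $K_0/K_1$ is the de Rham complex of $M|_{Y'}$, so
it suffices to show that $H^1(K_1)[1/p]=0$. Locally, contraction with
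$t\partial_t$ is a null-homotopy for multiplication by $a$ on $K_a/K_{a+1}$. Hence
$H^1(K_a)[1/p]$ is independent of $a \geq 1$.

By Lemma~\ref{free}, the higher local $\Ext$ sheaves of $N$ into the structure
sheaf are killed by a power of $p$. So after inverting $p$, $R\Gamma(K_a)$ agrees
with $\RHom(N, \calO_Y(-aY'))$, computed for crystals on $(Y,D+Y')$. This complex
is derived $\pi$-complete. Its reduction modulo $\pi$ is filtered as in
(\ref{ext}). For large $a$, Serre duality and Serre vanishing put all the
quotients in degrees at least $d \geq 2$. So its $H^1$ vanishes.
\end{proof}

\section{Some auxiliary moduli spaces}

We now construct a moduli space of crystals of a fixed rank $n$. We add a framing,
so that the objects have no automorphisms.

\subsection{Framed connections} \label{sec:framed}

Over a field, let $\calS$ be the category of semistable equivariant integrable log
connections with the reduced Hilbert polynomial of $\calO_Y$. It is abelian, and
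its objects have finite length. Fix a finite set $\Sigma$ of sections of $Y-D$, and
put $b=n+2$. A \emph{framing} of a crystal or connection $M$ over $R$ is a
collection of linear maps $\phi_y: M(y) \to R^b$ for $y \in \Sigma$. We call
$(M,\phi)$ \emph{stable} if each geometric fibre lies in $\calS$ and has no nonzero
subobject in $\calS$ killed by all the $\phi_y$.

A stable pair over a field has no automorphism $\alpha \neq 1$, even
infinitesimally, since $\phi$ kills the image of $\alpha-1$. Suppose the
Jordan--H\"older factors of $M \in \calS$ are locally free at some $y \in \Sigma$.
Then any framing with $\phi_y$ injective is stable.

\begin{prop} \label{framed}
Stable framed equivariant connections of rank $n$ with nilpotent residues have a
fine moduli scheme $\sN$, quasi-projective over $S$. If $S = \Spec \FF_q$, the
reduced closed subscheme $\sN_0$ on which the $p$-curvature is nilpotent is proper.
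\end{prop}
\begin{proof}
We use the construction of Simpson \cite[\S\S 3--4]{Sim}, extended to any
noetherian base by Langer \cite[Theorem~1.1]{L21}. For large $m$, there is a
quasi-projective scheme $Q$ parametrizing semistable connections with our Hilbert
polynomial together with a basis of $H^0(M(m))$. It has an affine map to a
quasi-projective quotient by the group $\GL$ of changes of basis. Let $Q' \to Q$
parametrize equivariant structures and framings, over the closed subscheme where the
residues are nilpotent. This map is affine and of finite type.

Apply King's numerical criterion \cite[Proposition~2.5]{King} to $Q'$ and the
character $\det$, using \cite{Ses} to work over $S$. A one-parameter subgroup has a
limit at $(M,\phi)$ exactly when its weight filtration comes from a filtration of $M$
in $\calS$, and $\phi$ kills the steps of negative weight. (We choose signs
accordingly.) If $(M,\phi)$ is stable, all weights are then nonnegative, so the
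pairing with $\det$ is positive unless the subgroup is trivial. If $\phi$ kills a
subobject $B \neq 0$, weight $-1$ on $H^0(B(m))$ and $0$ on a complement gives a
negative pairing. So the semistable and stable points are both our stable pairs.
Their stabilizers are trivial, so their quotient $\sN$ is a fine moduli scheme. It
is projective over $Q'/\!/\GL$.

It remains to show that the closed subset of $Q'/\!/\GL$ with nilpotent
$p$-curvature is proper. Each of its points has a representative with $\phi=0$. Take
an object of $\calS$ over a field $\kappa((z))$, with nilpotent residues and
$p$-curvature. Log differential operators act on it through a quotient which is
coherent over $\calO_Y$. So it has a coherent extension over $\kappa[[z]]$ stable
under these operators and under $G$, whose reflexive hull is a lattice. By
Grothendieck's existence theorem, the second alternative of Lemma~\ref{langton}
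would destabilize the generic fibre. So there is a semistable extension, and the
valuative criterion is satisfied.
\end{proof}

\subsection{Lifting the moduli space}

For a $\Lambda$-algebra $R$ with $p$ nilpotent, let $\calF(R)$ be the set of
isomorphism classes of stable framed equivariant crystals over $R$ of rank $n$ with
nilpotent residues. On algebras of characteristic $p$, this functor is the
completion of $\sN$ along $\sN_0$.

\begin{prop} \label{formal}
The functor $\calF$ is represented by a noetherian formal scheme $\fN$, formally
of finite type over $\Lambda$, with $\fN_{\red} = \sN_0$.
\end{prop}
\begin{proof}
We follow Schlessinger's method, using coherent functors as in \cite{Hall}. The
functor $\calF$ is a Zariski sheaf and commutes with filtered colimits. Its objects
have no automorphisms, by nilpotent d\'evissage from characteristic $p$. Patching
of flat modules on the local lifts gives
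\begin{equation} \label{patch}
\calF(R_1 \times_{R_0} R_2) = \calF(R_1) \times_{\calF(R_0)} \calF(R_2)
\end{equation}
whenever $R_2 \to R_0$ is surjective with nilpotent kernel.

Fix an affine open $\Spec A_0$ of $\sN_0$, with universal object
$\xi_0 = (M_0,\phi_0)$. Consider pairs $(B,\eta)$ in which $B$ is a finitely
generated $\Lambda$-algebra with a surjection to $A_0$, and $\eta \in \calF(B)$
lifts $\xi_0$. Say the pair has \emph{order $j$} if the kernel $\fb$ satisfies
$\fb^{j+1}=0$. We construct inductively an initial pair $(A_j,\xi_j)$ of order $j$.

For a finite $A_0$-module $J$, let $T(J)$ be the set of isomorphism classes of
square-zero extensions of $A_{j-1}$ by $J$ equipped with a lift of $\xi_{j-1}$. By
(\ref{patch}), $T$ is an $A_0$-linear functor. An automorphism of such an extension
is a derivation $A_{j-1} \to J$ inducing the trivial deformation of $\xi_0$ over
$A_0 \oplus J$. This derivation vanishes: for $j=1$ because $\Spec A_0 \to \sN$ is
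an immersion, and for $j>1$ by the initial property. So (\ref{patch}) shows that
$T$ is left exact.

Recall that a functor of $J$ is \emph{coherent} if it is the cokernel of a map of
representable functors. By \cite[\S\S 1--3]{Har}, coherent functors are closed under
kernels, cokernels and extensions, and a left exact one is representable. They
include $\Ext^i_{\calO}(N, N' \otimes J)$ for coherent sheaves on $Y_{A_0}$ with
$N'$ flat. By (\ref{ext}), they therefore include the equivariant crystalline groups
$e^i(J) = \Ext^i(M_0, M_0 \otimes J)$.

We show that $T$ is coherent by adding the data in turn. The functor $T_1$ of
extensions of $A_{j-1}$ is coherent, being computed by the naive cotangent complex.
Let $T_2$ add a lift of the equivariant crystal. Flat lifts as an $\calA$-module are
again crystals, so the obstruction theory of modules gives an exact sequence
\[
\Der(A_{j-1},J) \to e^1(J) \to T_2(J) \to T_1(J) \to e^2(J).
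\]
The automorphism group $U(J)$ of an object counted by $T_2$ is an extension of the
kernel of the first map by $e^0(J)$. Let $T_3$ add a lift of the framing. Then
\[
U(J) \to \bigoplus_y \Hom(M_0(y),J^b) \to T_3(J) \to T_2(J)
\to \bigoplus_y \Ext^1_{\calO}(M_0, y_*J^b)
\]
is exact. Finally, $T$ is the kernel of the map
$T_3(J) \to \bigoplus_i \Hom_{\calO}(M_0, M_0|_{D_i} \otimes J)$ given by $n$-th
powers of residues. Here $M_0|_{D_i}$ is flat, because the fibres of $M_0$ are
torsion-free. So $T$ is coherent, and $T = \Hom(J_j,-)$ for a finite module $J_j$.

Let $(A_j,\xi_j)$ be the universal extension, and let $\fa$ be the kernel of
$A_j \to A_0$. The initial property of $A_{j-1}$ splits $A_j/\fa^j \to A_{j-1}$
compatibly with the crystals. So the quotient map $J_j \to J_j/\fa^j$ is zero, and
$J_j = \fa^j$. Given $(B,\eta)$ of order $j$, a morphism from $(A_j,\xi_j)$ must
induce the unique morphism $A_{j-1} \to B/\fb^j$. It thus amounts to a morphism of
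extensions from $A_j$ to $A_{j-1} \times_{B/\fb^j} B$ respecting the lifts, and there
is exactly one. This completes the induction.

Since $A_j/\fa^j = A_{j-1}$, the ring $A = \varprojlim A_j$ is noetherian, adic and
formally of finite type. Let $R$ be finitely generated, and fix a map
$A_0 \to R_{\red}$. By (\ref{patch}), the points of $\calF(R)$ above this map are
the lifts of $\xi_0$ to $A_0 \times_{R_{\red}} R$. That ring is a filtered union of
finitely generated algebras surjecting onto $A_0$. So these points correspond to
the continuous maps $A \to R$ above the given one. Hence the $\Spf A$ represent
open subfunctors covering $\calF$.
\end{proof}

\subsection{Frobenius pullback on a curve}

Let $C$ be a smooth projective geometrically connected curve of genus $g_C$ over
$\FF_q$, with a reduced divisor and a rational point $c$ outside it. Choose a lift
$\calC$ of these data to $\ZZ_q$. The map $\Phi$ below is the Verschiebung of
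\cite{AY}. We give a construction which also yields (c).

\begin{prop} \label{curve}
There is a formal scheme $\fM$, formally of finite type over $\ZZ_q$ with
$\fM_{\red}$ projective, whose generic fibre $\calM$ is the coarse moduli space of
rank $n$ isocrystals on $C$ up to semisimplification. It has the following properties.
\begin{enumerate}
\item[(a)] Suitable powers of the coordinates of $h$ are functions on $\fM/p$.
Together with $p$, they generate an ideal of definition.
\item[(b)] Frobenius pullback defines a morphism $\Phi: \calM \to \calM$.
\item[(c)] There is a line bundle $\Theta$ on $\fM$, ample on $\fM_{\red}$, such that
$\Phi^{m*}\Theta \cong \Theta^{q^m} \otimes L_m$ on $\calM$ for all $m \geq 1$. Here
$L_m$ is a line bundle on $\fM$ which is trivial modulo $p$.
\end{enumerate}
\end{prop}
\begin{proof}
Carry out the construction of Section~\ref{sec:framed} for $\calC$ over $\ZZ_q$,
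with $G=1$ and $\Sigma=\{c\}$. Replace $Q$ by the reduced closure of the locus in its
generic fibre with nilpotent residues. Then $Q'$ is a vector bundle over $Q$, and we
obtain a projective surjection $\beta: \sN_C \to \sM = Q/\!/\GL$.

Unstable framings are not injective. Since $b=n+2$, they have codimension at least
three in each fibre of $Q' \to Q$, and removing them changes neither $H^0$ nor $H^1$
of the structure sheaf. Taking invariants, we find that $\beta_*\calO = \calO$ and
that $R^1\beta_*\calO$ vanishes in characteristic zero. So $R^1\beta_*\calO$ is
killed by some $p^a$.

The coordinates of $h$ are invariant functions on $Q/p$, so powers of them descend
to $\sM/p$ \cite{Ses}. Their common zero locus is proper, as in
Proposition~\ref{framed}. Let $\fM$ be the completion of $\sM$ along this locus, and
$\fN_C$ the completion of $\sN_C$ along its preimage. This gives (a). The universal
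connection $M$ on $\fN_C$ is a crystal, so each point of $\calM$ comes from an
isocrystal. The converse holds by Proposition~\ref{lattice}.

In characteristic zero, a log connection with nilpotent residues is semistable of
degree zero. So a family of isocrystals over a reduced rigid space defines, by GAGA,
a morphism to $\calM$. In particular $F^*M$ defines a morphism
$\fN_C^{\rig} \to \calM$. It is constant on the fibres of $\beta$, because $F^*$ is
exact. As $\beta$ is proper with $\beta_*\calO=\calO$, it factors through $\calM$.
This gives (b).

Put $A = \calO((g_C-1)c)$ and $\lambda(M) = \det R\Gamma(\calC, M \otimes A)^{-1}$.
Simpson's ample bundle on the quotient pulls back to a power of
$\det R\Gamma(M \otimes u)$, where
$u = P(m)[\calO(m')] - P(m')[\calO(m)]$, $P$ is the Hilbert polynomial and
$m' \gg m$. Take $\calO(1)$ to be a multiple of $c$. Then $u$ has negative rank and
Euler characteristic zero, so it is a negative multiple of $[A]$. Thus a power of
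$\lambda$ descends to an ample bundle on $\sM$.

Modulo $p$, the projection formula gives
$\lambda(F^{m*}M) = \det R\Gamma(C, M \otimes F^m_*A)^{-1}$. The class
$[F^m_*A] - q^m[A]$ in $K_0(C)$ has rank and degree zero, so it is killed by
$e = \#\Pic^0(C)(\FF_q)$. Hence the $e$-th power of
$\lambda(F^{m*}M) \otimes \lambda(M)^{-q^m}$ is trivial modulo $p$ on $\fN_C$. Its
$ep^{a+1}$-th power is trivial modulo $p^{a+2}$, so it has the form
$\exp(p^{a+2}x)$ with $x \in H^1(\fN_C,\calO)$. By the Leray sequence, $p^ax$ is the
pullback of some $x' \in H^1(\fM,\calO)$. So this power is the pullback of
$\exp(p^2x')$, which is trivial modulo $p$.

Take for $\Theta$ the descent of a sufficiently divisible power of $\lambda$; the
exponent is independent of $m$. The isomorphism in (c) then holds after pullback by
$\beta$. It holds on $\calM$ because $\beta_*\calO=\calO$.
\end{proof}

\section{Periodic points}

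\subsection{A fixed point theorem}

The following result does not involve crystals. Its proof shows that without
periodic points, certain compact operators on coherent cohomology would have no
nonzero eigenvalues. A Koszul complex then contradicts the invariance of the
constant function $1$.

\begin{theorem} \label{fixed}
Let $\fM$ be formally of finite type over $\ZZ_q$, with $\fM_{\red}$ projective and
generic fibre $\calM$. Suppose that $p$ and finitely many functions $h_i$ on $\fM/p$
generate an ideal of definition. Let $\Phi: \calM \to \calM$ have image in a
quasi-compact open subspace, and satisfy condition (c) of Proposition~\ref{curve}.
Then every nonempty closed analytic subset $Z$ with $\Phi(Z) \subseteq Z$ contains
a periodic $\Qbar_p$-point.
\end{theorem}
\begin{proof}
Give $Z$ its reduced structure, and suppose it has no periodic point. Choose $N$
divisible by $p$ and so large that
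$B = Z \cap \{|h_i| \leq |p|^{1/N} \text{ for all } i\}$ contains $\Phi(Z)$.

\emph{Vanishing.} A flat $p$-adic model of $B$ is obtained locally by adjoining
$T_i = \tilde h_i^N/p$, for lifts $\tilde h_i$, and taking the closure of $Z$. Since
$p$ divides $N$, the $T_i$ are well defined modulo $p$. They make the special fibre
projective over an affine space, with $\Theta$ relatively ample. Replace $\Theta$ by
a power. Serre vanishing and $p$-adic d\'evissage then give
\begin{equation} \label{vanish}
H^i(B, \Theta^a \otimes L) = 0 \qquad (i \geq 1,\ a \geq 1)
\end{equation}
for every line bundle $L$ on $\fM$ which is trivial modulo $p$. We may also assume
that $\Theta$ is very ample on the special fibre. Lifting sections, we get
$x_1,\dots,x_\nu \in H^0(B,\Theta)$ which define an injection of $B(\Qbar_p)$ into
projective space. Replacing $\Phi$ by an iterate, we may assume $q>\nu$. Write
$\Theta_m = \Phi^{m*}\Theta$.

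\emph{Compact operators.} The cohomology of a vector bundle $V$ on $B$ is computed
by the \v{C}ech complex of a finite affinoid cover, which is a bounded complex of
Banach spaces. Over a discretely valued field closed subspaces have complements, so
this complex is well defined and functorial up to continuous homotopy. The map
$\Phi^*: R\Gamma(B,V) \to R\Gamma(B,\Phi^*V)$ factors through restriction from the
set $B'$ defined by a larger $N$. As $\fM_{\red}$ is proper, $B$ is covered by
finitely many affinoids relatively compact in affinoids of $B'$. So $\Phi^*$ is
represented by a compact map of complexes \cite{Kie}.

For $s: \Phi^{m*}V \to V$, put $T_s = s \circ \Phi^{m*}$. It acts compactly on the
Hausdorff quotient $\overline{H}^i(V)$ of $H^i(B,V)$, so it has a trace there
\cite{Ser}. Suppose all powers of $T_s$ have trace zero on $\overline{H}^i(V)$ for
every $i$. We claim that $1-T_s$ is then bijective on $H^i(B,V)$. Indeed, Riesz
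theory splits the complex into a summand on which $1-T_s$ is invertible and a
finite-dimensional summand on which it is nilpotent. The cohomology of the second
summand injects into $\overline{H}^i(V)$. It vanishes, because the Fredholm
determinant there is $1$.

\emph{The traces vanish.} Let $e > 3\nu^2$ and $m \geq 1$. We show that $T_s$ has
trace zero on $\overline{H}^i(\Theta^{-e})$ for every
$s \in H^0(B, \Theta_m^e \otimes \Theta^{-e})$. Put $y_a = \Phi^{m*}x_a$. Since
$\Phi^m$ has no fixed point, the $\nu^2$ sections $x_ay_b - x_by_a$ of
$\Theta \otimes \Theta_m$ have no common zero. Their Koszul complex is therefore
exact. For $2 \leq j \leq \nu^2$, the bundle $\Theta_m^{e-j} \otimes \Theta^{-e-j}$
has no higher cohomology by (\ref{vanish}), since
\[
(e-j)q^m - (e+j) \geq e - 3\nu^2 \geq 1.
\]
So $s$ is a sum of terms $u(x_ay_b - x_by_a)$, with
$u \in H^0(B, \Theta_m^{e-1} \otimes \Theta^{-e-1})$.

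The operator $T_{ux_ay_b}$ is the composite
\[
\overline{H}^i(\Theta^{-e}) \xrightarrow{\ x_b\ } \overline{H}^i(\Theta^{1-e})
\xrightarrow{\ ux_a\Phi^{m*}\ } \overline{H}^i(\Theta^{-e}).
\]
The second map is compact, so we may compose in the other order without changing
the trace. The result is the trace of $ux_ax_b\Phi^{m*}$ on
$\overline{H}^i(\Theta^{1-e})$, which is symmetric in $a$ and $b$. Hence $T_s$ has
trace zero.

Now let $V$ be a direct sum of copies of $\Theta^{-e}$, and let $s: \Phi^*V \to V$
be any map. Each power of $T_s$ is a matrix of operators of the kind just treated.
So $1-T_s$ is bijective on $H^*(B,V)$.

\emph{The contradiction.} Fix $e>3\nu^2$, put $V = (\Theta^{-e})^{\oplus\nu}$, and
let $\delta: V \to \calO$ be the surjection $(x_1^e,\dots,x_\nu^e)$. For
$2 \leq j \leq \nu$, the bundle $\Theta_1^e \otimes \Theta^{-ej}$ has no higher
cohomology, since $q>\nu$. By the Koszul complex of $\delta$, each $\Phi^*x_a^e$ is
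a combination of the $x_b^e$. In other words, there is $s: \Phi^*V \to V$ with
$\delta \circ s = \Phi^*\delta$. The maps $\wedge^js$ make $\Phi$ act on the exact complex
\[
0 \to \wedge^\nu V \to \cdots \to \wedge^2V \to V \to \calO \to 0,
\]
with the usual action on $\calO$. For $j \geq 1$, the bundle $\wedge^jV$ is a sum of
copies of $\Theta^{-ej}$, so $1-T_{\wedge^js}$ is bijective on its cohomology. By the
five lemma, $1-\Phi^*$ is bijective on $H^0(B,\calO)$. But $B$ is nonempty and
$1-\Phi^*$ kills the function $1$.
\end{proof}

\subsection{Periodic isocrystals}

\begin{theorem} \label{periodic}
Let $(Y,D)$ and $G$ be defined over $\FF_q$, and fix finitely many pairs
$(g_j,y_j)$ with $g_j \in G$ and $y_j \in Y^{g_j}(\FF_q)$. Let $E$ be an admissible
equivariant isocrystal with coefficients in $\Qbar_p$. Then after enlarging $\FF_q$,
there is a periodic equivariant isocrystal $E'$ of the same rank with
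$\tr_{E'}(g_j,y_j) = \tr_E(g_j,y_j)$ for all $j$.
\end{theorem}
\begin{proof}
We enlarge $\FF_q$ as needed. For a closed point $y$ of $Y-D$, the locus in $Q$
where the sheaf is locally free at $y$ is open, and these loci cover $Q$. Choose
$\Sigma$ indexing a finite subcover. The sum of the Jordan--H\"older factors of an
object of rank $n$ in $\calS$ is again a point of $Q$. So every such object has a
stable framing, and this framing lifts to any lattice reducing to it.

The space $H_Y$ is finite-dimensional, so its elements are detected by finitely
many tangent vectors at distinct points of $Y-D$. By Bertini's theorem, there is a
curve $C$ which contains $\Sigma$ and these vectors, and is obtained by successive
hyperplane sections as in Proposition~\ref{lefschetz}. (If $d=1$, take $C=Y$.) Then
$H_Y \to H_C$ is injective.

Let $\fN$ be as in Proposition~\ref{formal}. On the reduction of $\fN^{\rig}$, the
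sheaves $M(y_j)$ are vector bundles by Lemma~\ref{free}, so the trace of $g_j$ on
them is locally constant. Let $\calN$ be the union of the reduced components on
which the isocrystal is admissible and has the traces of $E$. By
Proposition~\ref{lattice}, every admissible equivariant isocrystal of rank $n$ with
these traces occurs in $\calN$. Restriction to $C$ defines a morphism
$\rho: \calN \to \calM$, where $\calM$ is given by Proposition~\ref{curve}.

We claim that $\rho$ is proper. Take a point of $\calN$, with lattice $M$ and
isocrystal $E_1$. Then $\Mbar$ is locally free at a point of $\Sigma$, hence at the
generic point of $C$. So $r(E_1|_C) = r(E_1)$, by Lemma~\ref{hitchin} and the
injectivity of $H_Y \to H_C$. On both sides, $p$ and $h$ define the topology of the
formal model. So the loci $r \leq r_0$, for $r_0 \in p^{\QQ}$ close to $1$, are
quasi-compact and exhaust the two spaces. Thus $\rho$ is quasi-compact. Since
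$\sN_0$ is proper, $\calN$ is separated and without boundary, so $\rho$ is proper
\cite{Tem}.

By Kiehl's theorem \cite{Kie}, $Z = \rho(\calN)$ is a closed analytic subset. It is
nonempty. It is stable under $\Phi$, because $F^*$ preserves admissibility and the
traces at rational points. The image of $\Phi$ lies in a quasi-compact open subspace
by Lemma~\ref{hitchin}. So Theorem~\ref{fixed} gives $E_1$ in $\calN$ such that the
semisimplification of $E_1|_C$ is periodic.

If the semisimplification of an object is fixed by $F^{m*}$, then comparing lengths
shows that $F^{m*}$ permutes its simple constituents. So the constituents of
$E_1|_C$ are periodic. Their determinants have finite order, since a rank one
$F$-isocrystal over a finite field has finite order up to a constant twist
\cite[Lemma~6.1]{Abe2}.

We now use an argument from \cite[\S 1]{AE}. Forget $G$, let $E_0$ be a simple
constituent of $E_1$, and let $B \subseteq E_0|_C$ be a subobject of rank $a$. Some
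tensor power of the line $\wedge^aB$ is spanned by a horizontal section, which
extends to $Y$ by Proposition~\ref{lefschetz}. So the Tannaka group of $E_0$ preserves
the fibre of $\wedge^aB$, hence the fibre of $B$. Thus $E_0|_C$ is simple. It is
therefore periodic, and so is $E_0$, again by Proposition~\ref{lefschetz}.

Each simple equivariant constituent of $E_1$ is a quotient of some
$\bigoplus_{g \in G} g^*E_0$, which is a periodic equivariant object. So it is
periodic, by the same comparison of lengths. We may take for $E'$ the equivariant
semisimplification of $E_1$.
\end{proof}

\section{Companions and semistability}

We can now prove the two results announced in the introduction.

\begin{theorem} \label{main}
Let $X$ be a smooth connected variety over an algebraically closed field $k$ of
characteristic $p$, let $E$ be an overconvergent $F$-isocrystal of rank $n$ on $X$,
and let $\ell \neq p$. There is a lisse $\Qbar_\ell$-sheaf $V$ of rank $n$ on $X$ such
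that $\chi_{V,\gamma} = \chi_{E,\gamma}$ for every arc $\gamma$ of $X$.
\end{theorem}

\begin{cor} \label{maincor}
Let $E$ be an overconvergent $F$-isocrystal on a smooth variety $X$ over a perfect
field. There is a finite \'etale surjection $X' \to X$ with the following properties.
\begin{enumerate}
\item[(a)] The pullback of $E$ along every arc of $X'$ is semistable.
\item[(b)] Let $Z$ be a smooth variety with a strict normal crossings divisor
$\partial Z$. The pullback of $E$ along any morphism $Z - \partial Z \to X'$ extends
to a convergent log $F$-isocrystal on $(Z,\partial Z)$ with nilpotent residues.
\end{enumerate}
\end{cor}

\subsection{Descent to a finite field}

We begin with a specialization lemma in the style of Greenberg. It matters that the
point it produces is unramified, since we want a crystal on a fibre over a finite field.

\begin{lemma} \label{special}
Let $A$ be formally of finite type over $\ZZ_q$. Let $x: A \to W$ be a continuous
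$\ZZ_q$-algebra map, and let $\delta \in A$ satisfy $x(\delta) \neq 0$. Then for
some $q'$ there is a continuous $\ZZ_q$-algebra map $x': A \to \ZZ_{q'}$ with
$x'(\ker x) = 0$ and $x'(\delta) \neq 0$.
\end{lemma}
\begin{proof}
Write $A$ as a quotient of $\ZZ_q\langle T\rangle[[T']]$ and substitute $T' = pT''$.
This reduces us to $A = \ZZ_q\langle T_1,\dots,T_r\rangle$. Let $\fp = \ker x$. The
affinoid algebra $(A/\fp)[1/p]$ is generically smooth. So there are
$f_1,\dots,f_a \in \fp$, an $a \times a$ Jacobian minor $\Delta \notin \fp$, and
$c \notin \fp$, with $c\fp \subseteq (f_1,\dots,f_a)$.

Choose $N > 2v_p(x(\Delta)) + v_p(x(c\delta))$. Modulo $p^N$, the point $x$ lies over
$W_N(k_0)$ for a finitely generated $\FF_q$-algebra $k_0 \subset k$. Enlarge $k_0$ so
that the first nonzero Witt coordinates of $x(\Delta)$ and $x(c\delta)$ are units.
Map $k_0$ to a finite field $\FF_{q'}$. We obtain a solution of $f=0$ modulo $p^N$ at
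which $\Delta$ and $c\delta$ have the same valuations as before. Newton's lemma gives
an exact solution $x'$ with $x'(c\delta) \neq 0$, and $x'$ kills $\fp$.
\end{proof}

Let $X$ and $E$ be as in Theorem~\ref{main}, with $\dim X \geq 1$. By \cite{K11},
there is an alteration of $X$ with a normal crossings compactification to which $E$
extends with nilpotent residues. Dominate it by a Galois alteration
\cite[Theorem~7.3]{dJ}. We get $(Y,D)$ and $G$ as in Section~\ref{sec:crystals}, and
a proper $G$-invariant map $Y-D \to X$, such that $k(Y)^G$ is purely inseparable
over $k(X)$. The pullback of $E$ extends to an $F$-isocrystal on $(Y,D)$, which we
still call $E$. It is equivariant, because restriction to $Y-D$ is fully faithful
\cite[Theorem~6.4.5]{K07}. Choose a dense open $X^\circ \subseteq X$ such that $G$
acts freely on its preimage $Y^\circ$, and $Y^\circ/G \to X^\circ$ is finite and radicial.

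Let $g \in G$, and let $\Xi$ be a connected component of $Y^g$. A \emph{test curve}
for $(g,\Xi)$ is a smooth connected curve $T$ with an action of $\langle g\rangle$, a
fixed point $z$, and an equivariant map $T \to Y$ sending $z$ into $\Xi$ and $T-z$
into $Y^\circ$. If one exists over an extension of $k$, then one exists over $k$, by
spreading out. Choose a test curve $(T_j,z_j)$ for each of the finitely many pairs
$(g_j,\Xi_j)$ which have one, and let $y_j$ be the image of $z_j$.

By Proposition~\ref{lattice}, $E$ has an equivariant lattice $M$ with semistable
reduction. Give it a stable framing $\phi$ at a general point $y_0$. Choose $q$ so
that the traces $\tr_E(g_j,y_j)$ lie in $\ZZ_q$. Spread out $Y$, $D$, $Y^\circ$,
$\calO(1)$, the action of $G$, the point $y_0$ and the test curves over a smooth
connected affine $\FF_q$-scheme $S$, with $\Spec k \to S$ dominant. We may assume
that each $y_j$ stays in one stratum. Lift $S$ to $\Lambda$, and lift its $k$-point
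to a map $\Lambda \to W$.

Now $(M,\phi)$ is a point $x: A \to W$ of an affine open $\Spf A$ of the moduli
space $\fN$ over $\Lambda$. Put $A' = A/\ker x$. Choose $\delta \notin \ker x$ so that
the value of the universal crystal at each $y_j$ becomes free over $A'[1/p\delta]$.
This ring embeds in $W[1/p]$, so the trace of $g_j$ on that free module is the
constant $\tr_E(g_j,y_j)$. Lemma~\ref{special} gives a point $s \in S(\FF_{q'})$ and
an equivariant isocrystal on $(Y_s,D_s)$ with these same traces. It is admissible,
because $\Spf A'$ is connected.

Apply Theorem~\ref{periodic} and enlarge the finite field. We obtain an equivariant
$F$-isocrystal $E'$ of rank $n$ on $(Y_s,D_s)$, with coefficients in $\Qbar_p$, such that
\begin{equation} \label{same}
\tr_{E'}(g_j,y_{j,s}) = \tr_E(g_j,y_j) \qquad \text{for all } j.
\end{equation}

\subsection{Construction of the companion}

We use the following results about overconvergent $F$-isocrystals with
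$\Qbar_p$-coefficients on a smooth variety over a finite field.
\begin{enumerate}
\item[(i)] An irreducible object stays irreducible on a dense open subset. It has a
constant twist with determinant of finite order. That twist has a semisimple
$\ell$-adic \emph{companion}, meaning a lisse sheaf with the same Frobenius
polynomials at all closed points. See \cite{Abe1} for curves, and \cite{AE,K22} in general.
\item[(ii)] Companions on a curve have the same inertia characters at each point of
its completion. This is Deligne's theorem \cite[Th\'eor\`eme~9.8]{D73}, carried over
to isocrystals in \cite[Proposition~5.8]{CL}. The proof, by the functional equation
and highly ramified twists, does not depend on the field of coefficients.
\end{enumerate}
We also use two results of Kerz and Schmidt \cite[Propositions~4.1 and~4.2]{KS}. A
cover of a dense open subset of a smooth variety extends to an \'etale cover if it
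does so on every curve. It is tame along a normal crossings divisor if it is tame on
every curve.

\begin{proof}[Proof of Theorem~\ref{main}]
Descend $E'$ to an overconvergent $F$-isocrystal on $Y_s^\circ/G$. Semisimplify it,
and twist each constituent as in (i); neither operation changes the local
characters. Let $V_s$ be the pullback to $Y_s^\circ$ of the companion of the result.
It is equivariant and semisimple.

By (i), the constituents of $E'$ on $Y_s^\circ$ extend to $Y_s-D_s$, where they have
companions up to constant twists. So $V_s$ extends to $Y_s-D_s$, by Chebotarev's
theorem. On every curve in $Y_s^\circ$, the isocrystal $E'$ has unipotent local
monodromy, and by (ii) so does $V_s$. Wild inertia has finite image, so it acts
trivially. Hence $V_s$ is tame along $D_s$, and transversal curves show that its
monodromy there is unipotent. Applying (ii) and Lemma~\ref{traces}(b) to the curves
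$(T_{j,s}-z_{j,s})/\langle g_j\rangle$, we get
\begin{equation} \label{same2}
\tr_{V_s}(g_j,y_{j,s}) = \tr_{E'}(g_j,y_{j,s}).
\end{equation}

Let $S'$ be the strict localization of $S$ at $s$, and lift $\Spec k \to S$ to $S'$.
Tame covers of $Y-D$ over $S'$ are equivalent to tame covers of the closed fibre
\cite[XIII, \S 2]{SGA1}. So the geometric sheaf underlying $V_s$ extends, with its
equivariant structure, to a tame sheaf $V$ on $(Y-D)_{S'}$. It has unipotent
monodromy along $D$. Restrict $V$ to the fibre over $k$. Lemma~\ref{traces}(a),
applied along the section $y_j$ and then on $\Xi_j$, combines with (\ref{same}) and
(\ref{same2}) to give
\[
\tr_V(g_j,y) = \tr_E(g_j,y) \qquad \text{for all } y \in \Xi_j.
\]

The sheaf $V$ descends to $Y^\circ/G$, and so to $X^\circ$. Let $\gamma$ be an
algebraic arc of $X^\circ$, and let $\tau \in I$. After a purely inseparable
extension, which changes neither character, $\gamma$ lifts to $Y^\circ/G$. Normalize
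the corresponding curve in the $G$-torsor $Y^\circ$. This gives a test curve for
$g_\tau$ and the component containing the centre. So that pair is one of the
$(g_j,\Xi_j)$, and Lemma~\ref{traces}(b) gives
$\chi_{V,\gamma}(\tau) = \chi_{E,\gamma}(\tau)$.

Suppose such an arc extends to $\Spec k'[[t]] \to X$. Then its centre lies in $Y-D$,
so $\gamma^*V$ has finite monodromy. Its character $\chi_{E,\gamma}$ is constant, so
$\gamma^*V$ is unramified. By the criterion of Kerz and Schmidt, $V$ extends to a
lisse sheaf on $X$.

Finally, let $\gamma$ be any arc of $X$. Approximating its \'etale coordinates by
Laurent polynomials, we write it as a limit of algebraic arcs $\gamma_i$ of
$X^\circ$. By Lemma~\ref{approx}, $\chi_{E,\gamma_i} = \chi_{E,\gamma}$ for large $i$.
By Krasner's lemma, applied to a lattice in $V$ modulo each power of $\ell$, the
$\chi_{V,\gamma_i}$ converge to $\chi_{V,\gamma}$. Hence
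$\chi_{V,\gamma} = \chi_{E,\gamma}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
A cover over the algebraic closure is defined over a finite extension of the base
field. So we may assume that the base field is algebraically closed and that $X$ is
connected. Let $X'$ trivialize a lattice in $V$ modulo $\ell^2$.

For an arc $\gamma$ of $X'$, the eigenvalues of inertia on $V$ are roots of unity,
because $\chi_{V,\gamma}$ is the character of a finite group. They are congruent to
$1$ modulo $\ell^2$, so they equal $1$. Thus $\chi_{E,\gamma}$ is constant, which
proves (a).

For (b), apply (a) to the transversal arc at a geometric generic point of each
component of $\partial Z$. By \cite[Proposition~3.4.3]{K07}, the pullback of $E$ has
unipotent monodromy along $\partial Z$. It then extends by \cite[Theorem~6.4.5]{K07}.
\end{proof}

The corollary also holds for coefficients in a finite extension of the fraction
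field of the Witt ring, by restriction of scalars. The theorem shows that the
\'etale fundamental group governs the ramification of all overconvergent
$F$-isocrystals on $X$. For example, if every finite \'etale cover of $X$ is tame on
curves, then so is every overconvergent $F$-isocrystal. In general, the Swan
conductors of $E$ on all curves are those of one lisse sheaf.

The character $\chi_{E,\gamma}$ does not record the nilpotent monodromy operator.
Our construction need not preserve that operator, nor irreducibility, since
Theorem~\ref{fixed} gives the existence of periodic points and not their density. We
expect the following refinement, but do not prove it.

\begin{conj}
In Theorem~\ref{main}, the sheaf $V$ can be chosen to have the same monodromy
operators as $E$ along every arc, and to be irreducible if the isocrystal underlying
$E$ is absolutely irreducible.
\end{conj}

\begin{thebibliography}{99}
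\small

\bibitem{Abe1} T. Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{Abe2} T. Abe, Langlands program for $p$-adic coefficients and the petits camarades conjecture, \emph{J. reine angew. Math.} 734 (2018).

\bibitem{AE} T. Abe and H. Esnault, A Lefschetz theorem for overconvergent isocrystals with Frobenius structure, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).

\bibitem{AY} T. Abe and H. Yu, A Lefschetz fixed-point formula for moduli of isocrystals, arXiv:2612.37293.

\bibitem{And} Y. Andr\'e, Filtrations de type Hasse-Arf et monodromie $p$-adique, \emph{Invent. Math.} 148 (2002).

\bibitem{Ber} P. Berthelot, Sur le ``th\'eor\`eme de Lefschetz faible'' en cohomologie cristalline, \emph{C. R. Acad. Sci. Paris} 277 (1973).

\bibitem{CL} B. Chiarellotto and C. Lazda, Around $\ell$-independence, \emph{Compos. Math.} 154 (2018).

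\bibitem{dJ} A. J. de Jong, Smoothness, semi-stability and alterations, \emph{Publ. Math. IH\'ES} 83 (1996).

\bibitem{dJE} A. J. de Jong and H. Esnault, Integrality of the Betti moduli space, \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{D73} P. Deligne, Les constantes des \'equations fonctionnelles des fonctions $L$, Lecture Notes in Math. 349 (1973).

\bibitem{D15} P. Deligne, Comptage de faisceaux $\ell$-adiques, \emph{Ast\'erisque} 369 (2015).

\bibitem{Dri} V. Drinfeld, On a conjecture of Kashiwara, \emph{Math. Res. Lett.} 8 (2001).

\bibitem{EM} H. Esnault and V. Mehta, Simply connected projective manifolds in characteristic $p>0$ have no nontrivial stratified bundles, \emph{Invent. Math.} 181 (2010).

\bibitem{Fak} N. Fakhruddin, Questions on self maps of algebraic varieties, \emph{J. Ramanujan Math. Soc.} 18 (2003).

\bibitem{Ful} W. Fulton, A fixed point formula for varieties over finite fields, \emph{Math. Scand.} 42 (1978).

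\bibitem{SGA1} A. Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224 (1971).

\bibitem{Hall} J. Hall, Openness of versality via coherent functors, \emph{J. reine angew. Math.} 722 (2017).

\bibitem{Har} R. Hartshorne, Coherent functors, \emph{Adv. Math.} 140 (1998).

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge, 2010.

\bibitem{Kato} K. Kato, Logarithmic structures of Fontaine-Illusie, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins, 1989.

\bibitem{K01} K. S. Kedlaya, Unipotency and semistability of overconvergent $F$-crystals, arXiv preprint, February 2001.

\bibitem{K04} K. S. Kedlaya, A $p$-adic local monodromy theorem, \emph{Ann. of Math.} 160 (2004).

\bibitem{K07} K. S. Kedlaya, Semistable reduction for overconvergent $F$-isocrystals, I, \emph{Compos. Math.} 143 (2007).

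\bibitem{K11} K. S. Kedlaya, Semistable reduction for overconvergent $F$-isocrystals, IV, \emph{Compos. Math.} 147 (2011).

\bibitem{K22} K. S. Kedlaya, \'Etale and crystalline companions, I, \emph{\'Epijournal G\'eom. Alg\'ebrique} 6 (2022).

\bibitem{KS} M. Kerz and A. Schmidt, On different notions of tameness in arithmetic geometry, \emph{Math. Ann.} 346 (2010).

\bibitem{Kie} R. Kiehl, Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie, \emph{Invent. Math.} 2 (1967).

\bibitem{King} A. King, Moduli of representations of finite-dimensional algebras, \emph{Quart. J. Math.} 45 (1994).

\bibitem{L04} A. Langer, Semistable sheaves in positive characteristic, \emph{Ann. of Math.} 159 (2004).

\bibitem{L14} A. Langer, Semistable modules over Lie algebroids in positive characteristic, \emph{Doc. Math.} 19 (2014).

\bibitem{L21} A. Langer, Moduli spaces of semistable modules over Lie algebroids, arXiv:2107.03128.

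\bibitem{Meb} Z. Mebkhout, Analogue $p$-adique du th\'eor\`eme de Turrittin et le th\'eor\`eme de la monodromie $p$-adique, \emph{Invent. Math.} 148 (2002).

\bibitem{Ser} J.-P. Serre, Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques, \emph{Publ. Math. IH\'ES} 12 (1962).

\bibitem{Ses} C. S. Seshadri, Geometric reductivity over arbitrary base, \emph{Adv. Math.} 26 (1977).

\bibitem{Shi} A. Shiho, Crystalline fundamental groups I, \emph{J. Math. Sci. Univ. Tokyo} 7 (2000).

\bibitem{Sim} C. Simpson, Moduli of representations of the fundamental group of a smooth projective variety I, \emph{Publ. Math. IH\'ES} 79 (1994).

\bibitem{Tem} M. Temkin, On local properties of non-Archimedean analytic spaces, \emph{Math. Ann.} 318 (2000).

\bibitem{Tsu} N. Tsuzuki, Morphisms of $F$-isocrystals and the finite monodromy theorem for unit-root $F$-isocrystals, \emph{Duke Math. J.} 111 (2002).

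\end{thebibliography}

\end{document}
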